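\documentclass[11pt]{article}
\title{A single-exponential inverse-Ackermann bound\\ for lower envelopes of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{recurrence}[theorem]{Recurrence}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathcal F}}
\newcommand\G{{\mathcal G}}
\newcommand\eps{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We prove that the lower envelope of $n$ arcs of algebraic curves of
bounded degree has complexity at most $n\cdot 2^{O(\alpha(n))}$, where
$\alpha(n)$ is the inverse Ackermann function. The same bound therefore
holds for arbitrary semialgebraic functions of one variable of bounded
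description complexity. The previous bound came from
Davenport--Schinzel sequences, and had in the exponent a polynomial in
$\alpha(n)$ whose degree grows with the degree of the curves.

Consequently, the extremal Davenport--Schinzel sequences of order $6$
and higher cannot be realized by algebraic curves of any fixed degree.
For these orders, this gives a negative answer to the geometric
realizability problem throughout the semialgebraic setting.

The proof combines a recurrence of the type introduced by Nivasch (2010)
with a new invariant of a pair of curves, which counts sign changes among
certain coefficients of a Puiseux--Laurent series. It also applies to
finite-dimensional spaces of analytic functions on a compact interval.
\end{abstract}

\section{Introduction}

Let $\F$ be a family of $n$ real functions, each defined on an interval.
The \emph{lower envelope} of $\F$ assigns to $x$ the least value taken at
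$x$ by a function of $\F$. Its \emph{complexity} is the least number of
intervals (single points are allowed) into which $\R$ can be partitioned,
so that on each interval the envelope is undefined or coincides with one
function of $\F$.

Listing from left to right the functions that attain the envelope gives
the \emph{envelope sequence}. A sequence is a \emph{Davenport--Schinzel
sequence of order $s$} if adjacent terms are distinct and it contains no
alternation $a\ldots b\ldots a\ldots b\ldots$ of length $s+2$. Let
$\lambda_s(n)$ be the maximum length of such a sequence on $n$ symbols.
If the functions are continuous and every two of them meet at most $s$
times, then the envelope sequence has order $s$ when the functions are
defined everywhere, and order $s+2$ in general. This observation goes back
to Davenport and Schinzel \cite{DS}, and it underlies a large part of
computational geometry \cite{book}.

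The growth of $\lambda_s(n)$ was determined by Hart and Sharir \cite{HS},
Agarwal, Sharir, and Shor \cite{ASS}, Klazar \cite{klazar}, Nivasch
\cite{nivasch}, and Pettie \cite{pettie}:
\begin{equation}\label{eq_known}
\lambda_s(n)=
\begin{cases}
2n\alpha(n)+O(n), & s=3;\\
\Theta\bigl(n\cdot 2^{\alpha(n)}\bigr), & s=4;\\
\Theta\bigl(n\alpha(n)\cdot 2^{\alpha(n)}\bigr), & s=5;\\
n\cdot 2^{(1+o(1))\alpha(n)^t/t!}, & s\ge 6,\ t=\lfloor (s-2)/2\rfloor.
\end{cases}
\end{equation}

\subsection{Geometric realizations}

The bounds (\ref{eq_known}) are tight for envelopes of continuous
functions that are drawn for the purpose. The functions that arise in
applications are more special. They are distances, slopes, support
functions, or contact curves, and they are almost always semialgebraic of
bounded description complexity.

Call $f$ an \emph{arc of degree at most $D$} if $f$ is real-analytic on an
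open interval and $P(x,f(x))\equiv 0$ for some nonzero polynomial $P$ of
degree at most $D$. The graph of a semialgebraic function of bounded
description complexity consists of a bounded number of points and arcs of
bounded degree. So it is enough to study arcs.

Wiernik and Sharir \cite{WS} showed that the envelope of $n$ line segments
can have complexity $\Theta(n\alpha(n))$, matching $\lambda_3(n)$. Whether
the higher orders have natural geometric realizations is a long-standing
question; see Agarwal and Sharir \cite{survey} and Pettie
\cite[Section~8]{pettie}. In the negative direction, Nivasch \cite{zone}
proved that the Hart--Sharir sequences cannot be realized by chords of a
parabola. That result excludes one construction but gives no upper bound.
To our knowledge, the best published upper bound for arcs of degree $D$ is
$O(\lambda_s(n))$ with $s=O(D^2)$, which uses only the number of
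intersections between two arcs.

\subsection{Our results}

We show that for algebraic curves the hierarchy of growth rates in
(\ref{eq_known}) collapses.

\begin{theorem}\label{thm_main}
For every $D$ there is a constant $C$ such that the lower envelope of $n$
arcs of degree at most $D$ has complexity at most
$n\cdot 2^{C\alpha(n)}$. Hence the lower envelope of $n$ semialgebraic
functions of one variable, of bounded description complexity, has
complexity $n\cdot 2^{O(\alpha(n))}$.
\end{theorem}

This improves on the bound $\lambda_s(n)$ whenever $s\ge6$. Since
$\lambda_6(n)=n\cdot 2^{(1/2+o(1))\alpha(n)^2}$, and deleting functions
does not hide the remaining ones, we obtain:

\begin{corollary}
Fix $D$. For all large $n$ there is a Davenport--Schinzel sequence of
order $6$ on $n$ symbols that is not a subsequence of the envelope
sequence of any family of arcs of degree at most $D$.
\end{corollary}

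Here the arcs may cross each other far more than six times.

Theorem~\ref{thm_main} can replace $\lambda_s(n)$ in every argument that
uses it to bound an envelope of semialgebraic functions. For example, let
$n$ points move along algebraic trajectories of bounded degree. By the
reductions of Atallah \cite{atallah}, the nearest neighbor of one of them
changes at most $n\cdot2^{O(\alpha(n))}$ times. The closest pair, and in
the plane the convex hull, change at most $n^2\cdot 2^{O(\alpha(n))}$
times.

The proof is not limited to algebraic functions:

\begin{theorem}\label{thm_analytic}
Let $\mathcal V$ be a finite-dimensional space of functions that are
real-analytic on a neighborhood of a compact interval $I$. The lower
envelope over $I$ of $n$ functions from $\mathcal V$ has complexity
$n\cdot 2^{O(\alpha(n))}$.
\end{theorem}

This includes, on a compact interval, the solutions of a linear
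differential equation with constant coefficients, which are the functions
that Davenport and Schinzel set out to study.

\subsection{The technique}

In the recurrence of Nivasch \cite{nivasch}, a sequence is cut into layers.
A symbol may occur in many layers, and many times in each. The multiplicity
at level $d$ of the Ackermann hierarchy therefore satisfies roughly
$R_s(d)\approx R_s(d-1)R_{s-2}(d)$. This multiplication takes place at each
of $\alpha(n)$ levels, and it produces the powers of $\alpha(n)$ in
(\ref{eq_known}). We show that for algebraic curves only a bounded number
of levels can contribute more than a constant factor.

To a pair of functions and a suitable interval we attach a bounded integer
$\nu$, which is at least their number of intersections there. It has two
properties. First, $\nu$ drops by $2$ when we pass to a subinterval that
has occurrences of both functions on both sides. Second, a low value of
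$\nu$ is \emph{inherited}. Suppose the functions of a family pairwise have
$\nu\le\sigma$, where $\sigma$ is even. Then any further function has
$\nu\le\sigma$ with every member of the family, near all but a bounded
number of its own occurrences. The first property also holds for the plain
number of crossings. The second does not, and it is the geometric heart of
the proof.

Several ingredients have precedents. Cutting symbols into chunks, and
classifying these as concentrated or scattered, is taken from
\cite{nivasch}. The trees of Section~\ref{subsec_clusters} resemble
Pettie's derivation trees \cite{pettie}. Our cells are versions of the
one-dimensional complex cells of Binyamini and Novikov \cite{BN}, and the
smooth sets of Section~\ref{subsec_cells} are analogous to balanced
quadtrees \cite{BEG}. Rules of signs that use only the coefficients on a
Newton polygon appear in \cite{FNS,gunn}. For inheritance it is essential
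that we also count certain coefficients off the polygon.

\subsection{The Ackermann function and its inverse}

We use the conventions of \cite{nivasch}. Let $A_1(j)=2j$, and for $d\ge2$
let $A_d(0)=1$ and $A_d(j+1)=A_{d-1}(A_d(j))$. Then $A_2(j)=2^j$, and
$A_d(j+1)\ge 2A_d(j)$ for $d\ge 2$. Put
$\alpha(n)=\min\{d\ge1\mid A_d(3)\ge n\}$.

\subsection{Organization of this paper}

Section~\ref{sec_signs} defines $\nu$ and reduces both theorems to a
statement about \emph{tame} families. Section~\ref{sec_inherit} proves the
inheritance property. Section~\ref{sec_flat} sets up the combinatorial
problem, and Section~\ref{sec_rec} derives and solves the recurrence.
Appendices~\ref{app_tame} and~\ref{app_smooth} contain two technical
verifications.

\section{Counting sign changes on annuli}\label{sec_signs}

\subsection{Tame families}

A \emph{coordinate} is a function $t=\eps(z-c)$, where $c\in\R$ is its
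\emph{center} and $\eps=\pm1$. We work with series
$h=\sum_{\gamma}h_\gamma t^\gamma$ with real coefficients and exponents
$\gamma\in\frac1L\Z$. An exponent $\gamma$ is \emph{dominant} at radius $r$
if it maximizes $|h_\gamma|r^\gamma$. Dominant exponents are nondecreasing
in $r$.

\begin{definition}
Fix integers $D_0,L,S\ge1$ and $K_0\ge2$. A finite family $\F$ of
real-analytic functions on open intervals is \emph{tame} if each $f\in\F$
has a set $\Sigma_f\subset\C$ of at most $D_0$ points, including the finite
endpoints of its domain, such that:
\begin{itemize}
\item[(T1)] If an annulus $a\le|t|\le b$ with $b\ge4a>0$ avoids $\Sigma_f$,
and the interval $a\le t\le b$ meets the domain of $f$, then on this
interval $f$ is the sum of a series as above that converges absolutely on
the annulus.
\item[(T2)] Two distinct functions of $\F$ agree at no more than $D_0$
points.
\item[(T3)] If $f\ne g$ both satisfy the hypothesis of (T1) on
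$r/K_0\le|t|\le K_0r$, then the exponents dominant for $f-g$ at $r$ lie in
$[-S,S]$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm_tame}
The lower envelope of a tame family of $n$ functions has complexity
$n\cdot2^{O(\alpha(n))}$.
\end{theorem}

Appendix~\ref{app_tame} deduces Theorems~\ref{thm_main}
and~\ref{thm_analytic} from this. From now on $\F$ is tame, and all
constants, explicit or implicit, depend only on $D_0,L,S,K_0$.

\subsection{Visible exponents}

In this subsection all series are nonzero, and their dominant exponents lie
in $[-S,S]$ at all radii under discussion. Let $E=2SL+1$ be the number of
exponents in $[-S,S]$.

\begin{definition}
Let $0<p\le q$. An exponent $\gamma$ is \emph{visible} for $h$ on $[p,q]$
if
\[
|h_\gamma|q^\gamma\ge|h_\eta|q^\eta\ \text{ for all }\eta<\gamma,
\qquad
|h_\gamma|p^\gamma\ge|h_\eta|p^\eta\ \text{ for all }\eta>\gamma .
\]
Let $V(h;p,q)$ be the number of sign changes among the coefficients of the
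visible exponents, taken in increasing order of exponent.
\end{definition}

A visible exponent has a nonzero coefficient, and it stays visible if the
interval is enlarged. It lies between the least exponent dominant at $p$
and the greatest exponent dominant at $q$. Hence $V\le\sigma_0$, where
$\sigma_0=2SL$.

Let $K\ge5^L$ be a constant, to be fixed by Lemma~\ref{lemma_sector}. A
radius at which several exponents are dominant is a \emph{break}. There
are fewer than $E$ breaks. A radius $r$ is \emph{quiet} if $[r/K,Kr]$
contains no break. The following facts are immediate.
\begin{itemize}
\item[(Q1)] If $[r/5^L,5^Lr]$ contains no break, and in particular if $r$
is quiet, then on $|t|=r$ the dominant term is at least twice the sum of
the moduli of all other terms.
\item[(Q2)] If $p\le q$ are quiet, then the first and last exponents
visible on $[p,q]$ are those dominant at $p$ and at $q$. Hence
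$V(h;p,q)+V(h;q,r)\le V(h;p,r)$ for quiet $p\le q\le r$.
\item[(Q3)] Among any $E$ radii with consecutive ratios greater than
$K^2$, one is quiet. So with $K_1=K^{3E}$, every interval $[r,K_1r]$
contains a quiet radius.
\end{itemize}

We first prove a form of Descartes' rule of signs.

\begin{lemma}\label{lemma_sector}
If $K$ is large enough, then for all $h$ and all quiet $p\le q$, the number
of zeros of $h$ in the sector $p\le|t|\le q$, $|\arg t|\le1/K$, counted
with multiplicity, is at most $V(h;p,q)$.
\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples with $K\to\infty$. The breaks
in $[p,q]$ lie in $[Kp,q/K]$. Pass to a subsequence in which the number of
these breaks and the dominant exponents between them are fixed, and the
ratio of each two consecutive breaks has a limit in $[1,\infty]$. Divide
the breaks into maximal groups within which these limits are finite.

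Take a break $\rho$ in some group, and let $\gamma^-<\gamma^+$ be the
dominant exponents just before and just after the group. Divide $h(\rho t)$
by the modulus of its largest coefficient. The exponent $\gamma^+$ stays
dominant up to $|t|=R$, where $R\to\infty$, so the coefficient of each
$\eta>\gamma^+$ is at most $R^{\gamma^+-\eta}$ in modulus. The same holds
symmetrically below $\gamma^-$. Along a further subsequence, the normalized
series therefore converges locally uniformly near the positive axis to a
nonzero finite sum $U$, with exponents in $[\gamma^-,\gamma^+]$.

Since $q/\rho\to\infty$ and $p/\rho\to0$, every exponent that occurs in $U$
is eventually visible for $h$ on $[p,q]$, with the same sign. The ranges
$[\gamma^-,\gamma^+]$ of different groups share at most an endpoint. So the
numbers of sign changes of the sums $U$ add up to at most $V(h;p,q)$.

By (Q1), the modulus of every zero in the sector is within a factor $5^L$
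of a break. By Hurwitz's theorem, the number of such zeros near a given
group is eventually at most the number of positive zeros of $U$, with
multiplicity. By Descartes' rule, this is at most the number of sign
changes of $U$. Summing over the groups gives a contradiction.
\end{proof}

Next, visibility survives a small shift of the center.

\begin{lemma}\label{lemma_shift}
There is a constant $\theta>0$ with the following property. Let
$h=\sum h'_\eta (t')^\eta$ converge for $p/4\le|t'|\le4q$, let
$t=t'+\delta$ with $|\delta|\le\theta p$, and re-expand
$h=\sum h_\eta t^\eta$. If $\gamma\in[-S,S]$ is visible for the first
series on $[p,q]$, then it is visible for the second on $[p/2,2q]$, and
$h_\gamma$ has the sign of $h'_\gamma$.
\end{lemma}

\begin{proof}
The binomial series gives
$h_\eta=\sum_{k\ge0}\binom{\eta+k}{k}(-\delta)^kh'_{\eta+k}$. Put
$B_\eta=|h'_\gamma|q^{\gamma-\eta}$ for $\eta\le\gamma$, and
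$B_\eta=|h'_\gamma|p^{\gamma-\eta}$ for $\eta\ge\gamma$. Then
$|h'_\eta|\le B_\eta$ and $B_{\eta+k}\le p^{-k}B_\eta$. Therefore
\[
|h_\eta-h'_\eta|\le B_\eta\sum_{k\ge1}\binom{|\eta|+k}{k}\theta^k
=B_\eta\bigl((1-\theta)^{-|\eta|-1}-1\bigr).
\]
For small $\theta$, the ratio $h_\gamma/h'_\gamma$ is thus as close to $1$
as we wish. For $\eta\ne\gamma$ we have
$|h_\eta|\le B_\eta(1-\theta)^{-S-1-|\eta-\gamma|}$ and
$|\eta-\gamma|\ge1/L$. Hence, for small $\theta$,
$|h_\eta/h_\gamma|\le 2^{|\eta-\gamma|}B_\eta/|h'_\gamma|$, which is the
claim.
\end{proof}

The following lemma is the source of inheritance.

\begin{lemma}\label{lemma_diff}
Let $h,\tilde h$ be series in the same coordinate, and let $p\le q$ and
$Kq\le\tilde p\le\tilde q$. Suppose that $\gamma_0<\dots<\gamma_\tau$ are
visible both for $h$ on $[p,q]$ and for $\tilde h$ on
$[\tilde p,\tilde q]$, where $\tau\ge2$. Suppose also that
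$h_{\gamma_i}$ and $\tilde h_{\gamma_i}$ have the same sign, which
alternates with $i$. Then $u=\tilde h-h$ is nonzero, and
$V(u;p/K,K\tilde q)\ge\tau-1$.
\end{lemma}

\begin{proof}
Let $r_i=|\tilde h_{\gamma_i}/h_{\gamma_i}|$ and
$\Delta=\gamma_{i+1}-\gamma_i$. Visibility gives
$|h_{\gamma_{i+1}}/h_{\gamma_i}|\ge q^{-\Delta}$ and
$|\tilde h_{\gamma_{i+1}}/\tilde h_{\gamma_i}|\le\tilde p^{-\Delta}$. So
$r_{i+1}\le r_i/5$, and at most one $r_i$ lies in $[1/2,2]$.

For every other $\gamma=\gamma_i$ we have
$3|u_\gamma|\ge|h_\gamma|+|\tilde h_\gamma|$. Since $\gamma$ is visible for
both series on $[p,\tilde q]$, for $\eta<\gamma$ we get
\[
|u_\eta|\tilde q^\eta\le\bigl(|h_\gamma|+|\tilde h_\gamma|\bigr)
\tilde q^\gamma\le3|u_\gamma|\tilde q^\gamma .
\]
The analogous inequality holds at $p$ for $\eta>\gamma$. As
$K^{1/L}\ge3$, the exponent $\gamma$ is visible for $u$ on
$[p/K,K\tilde q]$.

The sign of $u_{\gamma_i}$ is that of $h_{\gamma_i}$ if $r_i>2$, and the
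opposite if $r_i<1/2$. So we obtain these signs from an alternating
sequence of length $\tau+1$ by reversing the signs of a final segment and
possibly omitting the term just before that segment. At least $\tau-1$ sign
changes remain.
\end{proof}

\subsection{Cells}\label{subsec_cells}

Put $H=2K_1$, and fix a constant $M$ that is sufficiently large in terms of
$K_0$, $K$, $H$, and $\theta$.

A \emph{cell} $\Omega$ consists of a coordinate $t$ and two radii
$0<a\le b$. Its \emph{trace} is the interval
$I(\Omega)=\{x\in\R\mid a\le t(x)\le b\}$. For $\lambda\ge1$ we write
\[
\Omega^\lambda=\{z\in\C\mid a/\lambda\le|t(z)|\le\lambda b\},\qquad
I^\lambda(\Omega)=\{x\in\R\mid a/\lambda\le t(x)\le\lambda b\}.
\]
A function $f\in\F$ is \emph{regular} on $\Omega$ if its domain meets
$I(\Omega)$ and $\Omega^M$ avoids $\Sigma_f$. Its domain then contains
$I^M(\Omega)$.

\begin{definition}
If $f,g\in\F$ are regular on $\Omega$, let
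\[
\nu(f-g;\Omega)=V(f-g;\,a/H,\,Hb)
\]
for $f\ne g$, and let $\nu(0;\Omega)=0$.
\end{definition}

By (T3) and the choice of $M$, the previous subsection applies to $f-g$ at
all the radii we use. In particular $\nu\le\sigma_0$. By (Q3) and
Lemma~\ref{lemma_sector}, if $f\ne g$ then $f-g$ has at most
$\nu(f-g;\Omega)$ zeros in $I(\Omega)$.

Write $\Omega'\prec\Omega$ if $I(\Omega')\subset I(\Omega)$ and
$(\Omega')^M\subset\Omega^2$. A function regular on $\Omega$ is then
regular on $\Omega'$.

\begin{lemma}\label{lemma_mono}
Let $\Omega'\prec\Omega$, let $f\ne g$ be regular on $\Omega$, and let
$u=f-g$ have $e$ zeros in $I(\Omega)\setminus I^M(\Omega')$. Then
$\nu(u;\Omega')+e\le\nu(u;\Omega)$.
\end{lemma}

\begin{proof}
Denote the data of $\Omega$ by $t,c,a,b$ and those of $\Omega'$ by
$t',c',a',b'$. By (Q3), choose radii $r_1\in[a/H,a/2]$ and
$r_4\in[2b,Hb]$ that are quiet for the $t$-expansion of $u$. Then
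$V(u;r_1,r_4)\le\nu(u;\Omega)$. The disk $|t|<a/2$ is disjoint from
$(\Omega')^M$, so there are two cases.

\emph{Case 1: the disk lies in the hole of $(\Omega')^M$.} Then
$t=t'+\delta$ with $|\delta|<a'/M$. Also $a\le2a'/M$ and $Mb'\le2b$. Choose
radii
\[
r_2\in[a'/(2HK_1),\,a'/(2H)],\qquad r_3\in[2Hb',\,2HK_1b']
\]
that are quiet for the $t$-expansion, so $r_1\le r_2\le r_3\le r_4$.
Lemma~\ref{lemma_shift} gives $\nu(u;\Omega')\le V(u;r_2,r_3)$. Each of the
$e$ zeros has $t\in[r_1,r_2]\cup[r_3,r_4]$, so
$e\le V(u;r_1,r_2)+V(u;r_3,r_4)$ by Lemma~\ref{lemma_sector}. Now apply
(Q2).

\emph{Case 2: the disk lies outside $(\Omega')^M$.} Then the whole disk
$|t'|\le Mb'$ lies in $\Omega^2$, and the $t'$-expansion of $u$ is a Taylor
series. Choose radii $p\in[a'/(HK_1),a'/H]$ and $q\in[Hb',HK_1b']$ that are
quiet for it, with dominant exponents $\gamma_p,\gamma_q$. By (Q1) and
Rouch\'e's theorem, $u$ has $\gamma_p$ zeros in $|t'|<p$ and $\gamma_q$
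zeros in $|t'|<q$.

The series $u(t')$ and $u(-t')$ have the same visible exponents. Two
consecutive visible exponents that differ by $1$ give a sign change in
exactly one of these series. Therefore
\[
V(u(t');p,q)+V(u(-t');p,q)\le\gamma_q-\gamma_p .
\]
By Lemma~\ref{lemma_sector}, the second term is at least the number of
zeros with $-q\le t'\le-p$. Hence $\nu(u;\Omega')$ plus the number of real
zeros with $-q<t'<p$ is at most $\gamma_q$.

Each of our $e$ zeros either has $-q<t'<p$ or lies outside the disk
$|t'|<q$. So $\nu(u;\Omega')+e$ is at most the number of zeros in the union
of this disk and $I(\Omega)$. Since $|c-c'|>Mb'$, that union lies in the
sector $r_1\le|t|\le r_4$, $|\arg t|\le1/K$. Lemma~\ref{lemma_sector}
finishes the proof.
\end{proof}

Finally, we need to cover the line efficiently by cells. The
\emph{intervals of} a finite set $P\subset\R$ are the components of
$\R\setminus P$. Given $w$, call $P$ \emph{smooth} if every compact subset
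of an interval of $P$ lies in the trace of a cell $\Omega$ such that
$\Omega^{3M}$ meets at most $w$ intervals of $P$.

\begin{lemma}\label{lemma_smooth}
There are constants $w$ and $C_1$ such that every finite nonempty
$P\subset\R$ is contained in a smooth set of size at most $C_1|P|$. The
construction commutes with translations.
\end{lemma}

The proof is in Appendix~\ref{app_smooth}. We fix this $w$, and call a cell
$\Omega$ \emph{admissible} for a finite set $X\subset\R$ if $\Omega^{3M}$
contains at most $w$ points of $X$.

\section{Inheritance}\label{sec_inherit}

A point $x$ is \emph{won} by $g\in\F$ if $g$ is defined at $x$, and
$g(x)<f(x)$ for every other $f\in\F$ defined at $x$. We first extract a
rapidly growing sequence from the points won by $g$.

\begin{lemma}\label{lemma_lac}
For every $N$ there is an $N'$ such that the following holds. Let
$Z\subset I(\Omega_0)$ be a finite set of at least $N'$ points won by $g$.
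Then there are points $x_1,\dots,x_N\in Z$ and a coordinate $t$ such that
the numbers $t_i=t(x_i)$ are positive and satisfy $t_{i+1}\ge4M^2t_i$.
Moreover, the cell $\Omega_*$ with coordinate $t$ and radii $t_1,t_N$
satisfies $\Omega_*\prec\Omega_0$, and $g$ is regular on $\Omega_*$.
\end{lemma}

\begin{proof}
Let $I_1$ be the convex hull of $Z$. Given $I_k$, cut it into $8M^2$ equal
parts, and let $I_{k+1}$ be the convex hull of the points of $Z$ in the
fullest part. For large $N'$ we can take as many steps as we like while
keeping two points. Let $c_*$ be a point of $Z$ in the last interval. Each
$I_k$ has an endpoint at distance between $|I_k|/2$ and $|I_k|$ from $c_*$.
Half of these endpoints lie on one side of $c_*$. They give an arbitrarily
long sequence with the required growth.

Let $\Omega_0$ have center $c$ and radii $a,b$, and put
$\delta=|c_*-c|\in[a,b]$. Consider the numbers $\delta$, $b$, and
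$|z-c_*|$ for $z\in\Sigma_g$. There are boundedly many of them, so we can
keep $N$ consecutive terms for which $[t_1/(2M),2Mt_N]$ contains none. Then
$g$ is regular on $\Omega_*$. Since $t_N\le b$, we have $2Mt_N<b$. Also,
either $2Mt_N<\delta$ or $t_1>2M\delta$. In both cases every
$z\in\Omega_*^M$ satisfies $a/2\le|z-c|\le2b$.
\end{proof}

Such a sequence traps every admissible cell through one of its points.

\begin{lemma}\label{lemma_trap}
In the situation of Lemma~\ref{lemma_lac}, let $2w+3\le i\le N-w-2$, and
let $\Omega$ be a cell admissible for $\{x_1,\dots,x_N\}$ with
$x_i\in I(\Omega)$. Then
$\Omega^M\subset\{t_{i-w-2}\le|t|\le t_{i+w+2}\}$.
\end{lemma}

\begin{proof}
Let $\Omega$ have center $c$ and radii $a,b$. Put $\delta=|t(c)|$ and
$r=|x_i-c|\in[a,b]$. If $\delta\ge4t_i$, then $x_1,\dots,x_i$ all lie in
$\Omega^2$, contrary to admissibility. So $\delta<4t_i$ and $r<5t_i$.

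For $l>i$ we now have $a\le t_l/2\le|x_l-c|\le2t_l$. One of
$x_{i+1},\dots,x_{i+w+1}$ lies outside $\Omega^{3M}$, so
$3Mb<2t_{i+w+1}$. This gives the upper bound.

For the lower bound, let $k=i-w-2>w$, and suppose that $z\in\Omega^M$ has
$|t(z)|<t_k$. If $\delta\ge2t_k$, then the distances from $c$ to
$z,x_1,\dots,x_k$ all lie in $[\delta/2,3\delta/2]$, so
$x_1,\dots,x_k\in\Omega^{3M}$. If $\delta<2t_k$, then for each of the $w+1$
indices $k<l<i$ we have
\[
|z-c|<3t_k\le t_l/2\le|x_l-c|\le2t_l\le t_i/2\le r,
\]
so $x_l\in\Omega^M$. Both cases contradict admissibility.
\end{proof}

\begin{lemma}[Inheritance]\label{lemma_inherit}
There is a constant $N_0$ with the following property. Let $\sigma\ge0$ be
even. Let $\G\subset\F$ be a possibly empty set of functions regular on a
cell $\Omega_0$, with $\nu(f-f';\Omega_0)\le\sigma$ for all $f,f'\in\G$.
Let $Z\subset I(\Omega_0)$ be a finite set of points won by some $g\in\F$.
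Then for all but at most $N_0$ points $x\in Z$, every cell $\Omega$
admissible for $Z$ with $x\in I(\Omega)$ satisfies:
\begin{enumerate}
\item[(i)] $\Omega\prec\Omega_0$, the function $g$ is regular on $\Omega$,
and $Z$ has points on both sides of $I^M(\Omega)$;
\item[(ii)] $\nu(f-g;\Omega)\le\sigma$ for every $f\in\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that too many points of $Z$ fail. Apply Lemma~\ref{lemma_lac} to
the failing points, with $N$ a large constant. Consider an index $i$ far
from both $1$ and $N$, and let $\Omega_i$ be a cell for which $x_i$ fails.
By Lemma~\ref{lemma_trap}, $\Omega_i$ satisfies (i). Hence there is
$f_i\in\G$ such that $h_i=f_i-g$ has $\nu(h_i;\Omega_i)>\sigma$. In
particular $f_i\ne g$.

Both $f_i$ and $g$ are regular on $\Omega_*$, and we expand $h_i$ in its
coordinate $t$. By Lemma~\ref{lemma_trap}, $\Omega_i\prec\Omega_i'$, where
$\Omega_i'$ has coordinate $t$ and radii $t_{i-w-2},t_{i+w+2}$. Since
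$4M^2\ge H$, Lemma~\ref{lemma_mono} gives
\[
V(h_i;\,t_{i-w-3},\,t_{i+w+3})>\sigma .
\]
By (Q3), choose radii that are quiet for $h_i$,
\[
p_i\in\{t_{i-w-2-E},\dots,t_{i-w-3}\},\qquad
q_i\in\{t_{i+w+3},\dots,t_{i+w+2+E}\}.
\]
The points $x_l$ are won by $g$, so $h_i$ is positive at $t=p_i$ and at
$t=q_i$. By (Q1) and (Q2), the first and last coefficients visible on
$[p_i,q_i]$ are positive. Thus $V(h_i;p_i,q_i)$ is even. Since $\sigma$ is
even, $V(h_i;p_i,q_i)\ge\sigma+2$.

Do this for $3^E+1$ indices $i$, spaced more than $2(w+2+E)$ apart. For two
of them, say $i<l$, the visible exponents and the signs of their
coefficients are the same. Since $h_l-h_i=f_l-f_i$, Lemmas~\ref{lemma_diff}
and~\ref{lemma_mono} give
\[
\sigma+1\le V(f_l-f_i;\,p_i/K,\,Kq_l)\le\nu(f_l-f_i;\Omega_*)
\le\nu(f_l-f_i;\Omega_0)\le\sigma ,
\]
a contradiction.
\end{proof}

The bound $\sigma$ in the conclusion is the same as in the hypothesis. This
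is what allows us to apply the lemma an unbounded number of times.

\section{Systems and flat sets}\label{sec_flat}

A \emph{symbol} is a finite nonempty set $X$ of points, all won by one
function $f_X$. A \emph{system} is a finite collection of disjoint symbols
in which symbols with the same function have disjoint convex hulls. We
denote by $n$ its number of symbols and by $W$ its number of points.

A system has \emph{order $s$} if no two symbols form an alternation of
length $s+2$. In an alternation of symbols with different functions, all
points but the first and last lie in both domains. So by (T2), every system
has order $s_0=D_0+2$.

A system is \emph{on $m$ blocks} if there is a set of $m-1$ \emph{cut
points}, none of them a point of the system, whose intervals (the
\emph{blocks}) each contain at most one point of each symbol. We will
enlarge this set using Lemma~\ref{lemma_smooth}. After translating the
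original cut points slightly, we may always assume that the new points also
avoid the system.

\begin{definition}
A set $Y$ of points of a system is \emph{$\sigma$-flat} if the following
holds. Let $x,x'\in Y$ (possibly equal) belong to symbols $X,X'$, and let
$\Omega$ be a cell admissible for both $X$ and $X'$, with
$x,x'\in I(\Omega)$. Then $f_X$ and $f_{X'}$ are regular on $\Omega$, and
$\nu(f_X-f_{X'};\Omega)\le\sigma$. We denote by $\varphi_\sigma$ the
maximum size of a $\sigma$-flat set.
\end{definition}

A \emph{subsystem} is obtained by replacing each symbol by any number of
its subsets with disjoint convex hulls. A cell admissible for a set is
admissible for its subsets. Hence a set that is $\sigma$-flat in a
subsystem is $\sigma$-flat in the original system.

\begin{lemma}\label{lemma_ends}
For a system on $m$ blocks, $\varphi_{\sigma_0}\ge W-N_0n$ and
$\varphi_0\le n+O(m)$.
\end{lemma}

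\begin{proof}
Every finite set lies in the trace of some cell. Apply
Lemma~\ref{lemma_inherit} with $\G=\emptyset$ to each symbol, and delete
the exceptional points. Since $\nu\le\sigma_0$ always, the rest is
$\sigma_0$-flat.

For the second bound, extend the cut points to a smooth set of size $O(m)$.
The points of the system in one of its intervals lie in the trace of a cell
that is admissible for all symbols. Two distinct functions that are regular
on this cell and win points of its trace must cross there, so they have
$\nu\ge1$. Thus the points of a $0$-flat set in this interval are all won
by one function. They belong to symbols with disjoint convex hulls, so all
but two of these symbols are singletons.
\end{proof}

\subsection{Hierarchies and clusters}\label{subsec_clusters}

A \emph{hierarchy} is a chain of finite sets
$P_0\supset P_1\supset\dots\supset P_J=\emptyset$, where $P_0$ contains the
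cut points. The intervals of $P_j$ are the \emph{$j$-layers}. A set has
\emph{scale $j$} if it lies in one $(j+1)$-layer and has at most one point
in each $j$-layer. An \emph{$N$-cluster} is a set of $N$ points that has
some scale.

Let $x$ be a point of a symbol $X$. Say that $X$ \emph{branches} at $(x,j)$
if it has a point in the $(j+1)$-layer of $x$ but outside the $j$-layer of
$x$. Call $X$ \emph{deep} if, for some $x$, it branches at $(x,j)$ for at
least $2s+3$ values of $j$.

\begin{lemma}\label{lemma_deep}
A system of order $s$ has at most $2(|P_0|+1)J^{s+2}$ deep symbols. If $X$
is not deep, then every $N^{2s+2}$ points of $X$ include an $N$-cluster,
for each $N\ge2$.
\end{lemma}

\begin{proof}
For a deep symbol, $s+2$ of the branchings at $x$ are to the same side of
$x$. Record the $0$-layer of $x$, the side, and these $s+2$ values of $j$.
Two symbols with the same record both meet each of $s+2$ disjoint
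intervals, so they form an alternation of length $s+2$. This proves the
first claim.

The layers that meet a subset of $X$ form a tree under inclusion, whose
leaves correspond to its points. If $X$ is not deep, each root-to-leaf path
has at most $2s+2$ nodes with more than one child. If the subset has no
$N$-cluster, every node has fewer than $N$ children. It then has at most
$(N-1)^{2s+2}$ points.
\end{proof}

\subsection{Merging flat sets}

Suppose now that $P_0,\dots,P_{J-1}$ are smooth. For each $j$-layer
$\Lambda$ with $j<J$, fix a cell $\Omega_\Lambda$ whose trace contains all
points of the system in $\Lambda$, such that $\Omega_\Lambda^{3M}$ meets at
most $w$ of the $j$-layers. This cell is admissible for every set of scale
at least $j$.

\begin{lemma}\label{lemma_merge}
Let $\sigma\ge0$ be even, and suppose that each symbol of a system has been
assigned a scale. For each $j$ and each $(j+1)$-layer $\Lambda$, let
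$Y_\Lambda$ be $\sigma$-flat in the system formed by the symbols of scale
$j$ inside $\Lambda$. Then
$\varphi_\sigma\ge\sum_{j,\Lambda}|Y_\Lambda|-N_0n$.
\end{lemma}

\begin{proof}
We process the scales in decreasing order, and maintain a $\sigma$-flat set
$Y$. At scale $J-1$ the only layer is $\R$, and we take $Y=Y_\R$.

Let $j<J-1$, and let $\Lambda$ be a $(j+1)$-layer. Let $\G$ consist of the
functions that win the points of $Y\cap\Lambda$ of scale greater than $j$.
The cell $\Omega_\Lambda$ is admissible for their symbols. So the functions
of $\G$ are regular on $\Omega_\Lambda$, and pairwise have $\nu\le\sigma$
there. Apply Lemma~\ref{lemma_inherit} to each symbol of scale $j$ in
$\Lambda$, with this $\G$ and with $\Omega_0=\Omega_\Lambda$. Add to $Y$
the points of $Y_\Lambda$ that are not exceptional.

We check that $Y$ stays flat. Let $x$ be a new point, let $x'\in Y$, and
let $\Omega$ be a cell as in the definition of flatness. By (i),
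$I(\Omega)$ lies in the convex hull of the symbol of $x$, so
$x'\in\Lambda$. If $x'$ has scale $j$, then $x,x'\in Y_\Lambda$ and we are
done. Otherwise the function of $x'$ belongs to $\G$, and we are done by
(i) and (ii).
\end{proof}

\section{Bounding the size of a system}\label{sec_rec}

Fix an integer $\kappa\ge s_0+2$ with $2^\kappa\ge2C_1$. Let
$1\le s\le s_0$, let $\sigma\in\{0,2,\dots,\sigma_0\}$, and let $d\ge2$.
Define $R_{s,\sigma}(d)$ as the least positive integer $R$ such that
\begin{equation}\label{eq_R}
W\le R\cdot\bigl(n+J^{s+2}m+\varphi_\sigma\bigr)
\end{equation}
for every $J\ge1$ and every system of order $s$ on
$m\le A_d(J)^\kappa$ blocks. Here $\F$ ranges over all tame families with
the given parameters. The arguments below show that this number is finite.
By Lemma~\ref{lemma_ends}, there is an integer constant $C_2$ such that the
same systems satisfy
\begin{equation}\label{eq_R0}
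W\le C_2R_{s,0}(d)\cdot\bigl(n+J^{s+2}m\bigr).
\end{equation}

To cut a system into \emph{chunks} of size $k$, split each symbol from left
to right into sets of $k$ consecutive points, and discard the fewer than
$k$ points left over. The chunks form a subsystem of the same order. If
there are $n'$ of them, then $W\le k(n+n')$.

\begin{lemma}\label{lemma_base}
The numbers $R_{1,\sigma}(d)$, $R_{s,\sigma_0}(d)$, and $R_{s,\sigma}(2)$
are bounded by a constant.
\end{lemma}

\begin{proof}
In a system of order $1$ the symbols have disjoint convex hulls, so
$W\le n+m$. The case $\sigma=\sigma_0$ follows from Lemma~\ref{lemma_ends}.
If $d=2$ then $m\le2^{\kappa J}$. Merging the blocks repeatedly in pairs
gives a hierarchy of depth $\kappa J$ with no $3$-clusters. By
Lemma~\ref{lemma_deep}, every chunk of size $3^{2s+2}$ is deep, so there
are $O(J^{s+2}m)$ such chunks.
\end{proof}

\begin{recurrence}\label{rec_main}
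There is a constant $C_3$ such that, for $s\ge2$, $\sigma<\sigma_0$, and
$d\ge3$,
\[
R_{s,\sigma}(d)\le C_3\bigl(R_{s,\sigma}(d-1)
+R_{s-1,0}(d)\,R_{s,\sigma+2}(d-1)\bigr).
\]
\end{recurrence}

\begin{proof}
Take a system of order $s$ on $m\le A_d(J)^\kappa$ blocks, and put
$\ell_j=A_d(j)^\kappa$. We may assume that $m\ge2$ and that $J$ is minimal,
so $\ell_{J-1}<m\le\ell_J$.

\paragraph{The hierarchy.}
Let $P_J=\emptyset$. For $j=J-1,\dots,0$, apply Lemma~\ref{lemma_smooth} to
the union of $P_{j+1}$ and every $\ell_j$-th cut point, and call the result
$P_j$. Then $|P_j|\le C_1(|P_{j+1}|+m/\ell_j)$. Since
$\ell_{j+1}\ge2C_1\ell_j$, induction gives $|P_j|\le2C_1m/\ell_j$. Thus
there are $O(m/\ell_j)$ $j$-layers, and each meets at most $\ell_j$ blocks.

\paragraph{Using level $d-1$.}
We will use the following claim twice. Let $\tau\in\{\sigma,\sigma+2\}$,
and consider a subsystem with $n'$ symbols, each of which has a scale and
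has exactly $(N_0+2)R_{s,\tau}(d-1)$ points. Then this subsystem has
\begin{equation}\label{eq_claim}
\varphi_\tau\ge n'-O(Jm).
\end{equation}

Indeed, let $\Lambda$ be a $(j+1)$-layer that contains $m_\Lambda$
$j$-layers and $n_\Lambda$ symbols of scale $j$. These symbols form a
system on $\min\{m_\Lambda,\ell_{j+1}\}$ blocks, since we may use either
the $j$-layers or the original blocks. Now
$\ell_{j+1}=A_{d-1}(A_d(j))^\kappa$ and $A_d(j)^{s+2}\le\ell_j$. So
(\ref{eq_R}) at level $d-1$, with $A_d(j)$ in place of $J$, gives a
$\tau$-flat set $Y_\Lambda$ with
\[
|Y_\Lambda|\ge(N_0+1)n_\Lambda-\ell_jm_\Lambda .
\]
For each $j$, the terms $\ell_jm_\Lambda$ sum to $O(m)$.
Lemma~\ref{lemma_merge} now yields (\ref{eq_claim}).

\paragraph{Classifying the chunks.}
Put $N=2N_0+1$, and let
\[
k_1=2C_2R_{s-1,0}(d),\quad
k_2=(N_0+2)R_{s,\sigma+2}(d-1),\quad
k_3=(N_0+2)R_{s,\sigma}(d-1).
\]
Cut the system into chunks of size $k=N^{2s+2}k_3+k_1k_2$. Each chunk has a
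unique \emph{height} $j\in\{0,\dots,J-1\}$ such that it lies in one
$(j+1)$-layer but not in one $j$-layer. Call a chunk of height $j$
\begin{itemize}
\item \emph{concentrated} if it has at least $k_1$ points in some
$j$-layer;
\item \emph{scattered} if it meets at least $k_3$ different $j$-layers;
\item \emph{rich} if it is not deep, concentrated, or scattered.
\end{itemize}
We count each kind separately. By Lemma~\ref{lemma_deep}, there are
$O(J^{s+2}m)$ deep chunks.

\paragraph{Concentrated chunks.}
Fix a $j$-layer $\Lambda$ that meets $m'$ blocks. Take the chunks of height
$j$ that have at least $k_1$ points in $\Lambda$ and also a point to its
left. Their restrictions to $\Lambda$ form a system of order $s-1$, because
any alternation in $\Lambda$ can be extended to the left. If there are $n'$
of them, then (\ref{eq_R0}) gives
$k_1n'\le(k_1/2)(n'+J^{s+1}m')$, so $n'\le J^{s+1}m'$. The same holds for
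the right side. For each $j$, the numbers $m'$ sum to $O(m)$. So there are
$O(J^{s+2}m)$ concentrated chunks.

\paragraph{Scattered chunks.}
From each scattered chunk of height $j$, select $k_3$ points in different
$j$-layers. They form a set of scale $j$. By (\ref{eq_claim}) with
$\tau=\sigma$, the number of scattered chunks is at most
$\varphi_\sigma+O(Jm)$, where $\varphi_\sigma$ refers to the original
system.

\paragraph{Rich chunks.}
Let there be $n'$ rich chunks. By the choice of $k$, a rich chunk of height
$j$ has at least $N^{2s+2}$ points in each of $k_2$ different $j$-layers.
By Lemma~\ref{lemma_deep}, it has an $N$-cluster in each of these layers,
necessarily of scale less than $j$. Choose a \emph{representative} point in
each of these $k_2$ clusters. The representatives of the chunk form a
symbol of scale $j$. By (\ref{eq_claim}) with $\tau=\sigma+2$, the system
of these symbols has a $(\sigma+2)$-flat set $Y^*$ with
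$|Y^*|\ge n'-O(Jm)$.

Keep only the clusters whose representatives lie in $Y^*$, and regard each
of them as a symbol. They form a subsystem with $|Y^*|$ symbols. Fix $i$
and an $(i+1)$-layer $\Lambda$, and consider the kept clusters of scale $i$
in $\Lambda$. They come from chunks of heights between $i+1$ and $J-1$. So
$\Omega_\Lambda$ is defined, and it is admissible for the sets of
representatives of those chunks. Since $Y^*$ is $(\sigma+2)$-flat, the
functions of these clusters are regular on $\Omega_\Lambda$, and pairwise
have $\nu\le\sigma+2$ there.

Apply Lemma~\ref{lemma_inherit} to each of these clusters, with
$\G=\emptyset$ and $\Omega_0=\Omega_\Lambda$. Let $Y_\Lambda$ be the set of
their points that are not exceptional. We claim that $Y_\Lambda$ is
$\sigma$-flat in the system of these clusters.

Let $x,x'\in Y_\Lambda$ belong to clusters $Z,Z'$, and let $\Omega$ be
admissible for both, with $x,x'\in I(\Omega)$. By (i),
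$\Omega\prec\Omega_\Lambda$, so both functions are regular on $\Omega$. If
$f_Z=f_{Z'}$ there is nothing more to prove. Otherwise, again by (i), both
$Z$ and $Z'$ have points on each side of $I^M(\Omega)$. So $f_Z-f_{Z'}$ has
a zero in $I(\Omega_\Lambda)$ on each side of $I^M(\Omega)$. By
Lemma~\ref{lemma_mono},
\[
\nu(f_Z-f_{Z'};\Omega)\le\nu(f_Z-f_{Z'};\Omega_\Lambda)-2\le\sigma ,
\]
as claimed.

Each kept cluster contributes at least $N-N_0$ points to its set
$Y_\Lambda$. Lemma~\ref{lemma_merge} therefore gives a $\sigma$-flat set of
size at least $(N-2N_0)|Y^*|=|Y^*|$. Hence
$n'\le\varphi_\sigma+O(Jm)$.

\paragraph{Conclusion.}
There are at most $2\varphi_\sigma+O(J^{s+2}m)$ chunks altogether. Thus
$W=O\bigl(k\,(n+J^{s+2}m+\varphi_\sigma)\bigr)$, and the recurrence follows
from the definition of $k$.
\end{proof}

\subsection{Applying the recurrence}

The product in Recurrence~\ref{rec_main} does not involve $R_{s,\sigma}$
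itself. This is the difference from the recurrence for general
Davenport--Schinzel sequences.

\begin{corollary}\label{cor_R}
We have $R_{s,\sigma}(d)\le2^{O(d)}$.
\end{corollary}

\begin{proof}
Use induction on $s$, and for each $s$ downward induction on $\sigma$. The
base cases are given by Lemma~\ref{lemma_base}. By induction, the product
in Recurrence~\ref{rec_main} is at most $B^d$ for some constant $B$. Thus
$R_{s,\sigma}(d)\le C_3(R_{s,\sigma}(d-1)+B^d)$, and
$R_{s,\sigma}(2)=O(1)$. The claim follows.
\end{proof}

Take $J=3$ and $d=\max\{2,\alpha(m)\}$ in (\ref{eq_R0}). We find that every
system on $m$ blocks satisfies
\begin{equation}\label{eq_final}
W\le2^{O(\alpha(m))}(n+m).
\end{equation}
The passage from blocks to envelopes is standard \cite{ASS,nivasch}.

\begin{proof}[Proof of Theorem~\ref{thm_tame}]
Let $\mu_s(n)$ be the maximum length of an increasing sequence of won
points whose winners form a Davenport--Schinzel sequence of order $s$ on at
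most $n$ functions. Between consecutive endpoints of domains, the envelope
is undefined or continuous. Where it is defined, all but finitely many
points are won. Hence its complexity is at most $\mu_{s_0}(n)+O(n)$.

We prove $\mu_s(n)\le n\cdot2^{O(\alpha(n))}$ by induction on $s\le s_0$.
For $s\le1$ we have $\mu_s(n)\le n$. For $s\ge2$, remove from a longest
sequence the first and last occurrence of each function. The remaining
points form at most $2n$ runs. Each run has order $s-2$, because all its
functions also occur before and after it. Let $n_i$ be the number of
functions in the $i$-th run.

Keeping one point for each function in each run gives a system on at most
$2n$ blocks, with at most $n$ symbols and $\sum n_i$ points. By
(\ref{eq_final}), $\sum n_i\le n\cdot2^{O(\alpha(n))}$. Therefore
\[
\mu_s(n)\le2n+\sum_i\mu_{s-2}(n_i)
\le2n+2^{O(\alpha(n))}\sum_in_i\le n\cdot2^{O(\alpha(n))}.\qedhere
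\]
\end{proof}

\section{Conclusion and open problems}

For algebraic curves of bounded degree, the exponent in the envelope bound
is at most linear in $\alpha(n)$. We have not addressed lower bounds, and
our theorem does not decide which of the orders $4$ and $5$ can be
realized. We also have not estimated the dependence of $C$ on $D$. This
would require an effective version of Lemma~\ref{lemma_sector}.

Does a single face in an arrangement of $n$ algebraic arcs have complexity
$n\cdot2^{O(\alpha(n))}$? Different parts of the boundary of a face can lie
over the same interval, and we do not have a substitute for
Lemma~\ref{lemma_smooth} in that situation.

Does Theorem~\ref{thm_main} extend to every family definable in an
o-minimal structure? A natural test case is given by polynomials with a
bounded number of monomials and arbitrary degrees, for which (T3) fails.

\appendix

\section{Examples of tame families}\label{app_tame}

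\begin{proof}[Proof of Theorem~\ref{thm_main}]
If two arcs coincide on an interval, replace them by their union, which is
again an arc of degree at most $D$. This does not change the envelope, and
it changes its complexity by $O(n)$ in total. We show that the resulting
family is tame.

Let $P(x,y)$ be an irreducible polynomial that vanishes on the graph of
$f$. Let $\Sigma_f$ consist of the endpoints of the domain and the zeros of
the leading coefficient and of the discriminant of $P$ with respect to $y$.
On an annulus that avoids $\Sigma_f$, the function $f$ continues
analytically, and going around the annulus permutes at most $D$ branches.
So $f$ is a single-valued holomorphic function of $t^{1/L}$, where $L=D!$.
Its Laurent series gives (T1).

Let $h=f-g$ with $f\ne g$ and overlapping domains. By taking resultants,
$Q(t,h)\equiv0$ for a nonzero polynomial $Q$ of degree at most
$D_1=D_1(D)$. Since $h\not\equiv0$, we may assume that $Q(t,0)\not\equiv0$.
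Hence $h$ has at most $D_1$ real zeros, which gives (T2).

For (T3), put $G=(D_1+1)^2$ and $K_0=2(4G^2)^{G^2+1}$. Let
$u(\rho)=\max_\eta|h_\eta|\rho^\eta$, and let $v(\rho)$ be the maximum of
$|h|$ over all its branches on $|t|=\rho$. Cauchy's inequality and a
geometric series give
\[
u(\rho)\le v(\rho)\le B\max\{u(\rho/2),u(2\rho)\},\qquad
B=2/(1-2^{-1/L}).
\]
Suppose that $\gamma>0$ is dominant at $r$. Then $u(\rho)/\rho^\gamma$ is
nondecreasing for $\rho\ge r$. So for $\rho\ge2r$ and $\rho'\ge2\rho$,
\begin{equation}\label{eq_growth}
v(\rho')\ge(\rho'/2\rho)^\gamma u(2\rho)
\ge(\rho'/2\rho)^\gamma v(\rho)/B .
\end{equation}

At a point where $v(\rho)$ is attained, the monomials of $Q(t,h)$ sum to
zero. Hence the two largest of them have moduli within a factor $G$ of each
other. Among the radii $r(4G^2)^k$, $1\le k\le G^2+1$, there are two,
$\rho<\rho'$, that give the same pair of monomials, say multiples of
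$t^ih^j$ and $t^{i'}h^{j'}$. Then
\[
G^{-2}\le(\rho'/\rho)^{i-i'}\bigl(v(\rho')/v(\rho)\bigr)^{j-j'}\le G^2 .
\]
Since $\rho'/\rho>G^2$, we must have $j\ne j'$. Therefore
$v(\rho')/v(\rho)\le G^2(\rho'/\rho)^{D_1}$. We also have
$\rho'/2\rho\ge(\rho'/\rho)^{1/2}\ge2$, so (\ref{eq_growth}) gives
$\gamma\le2D_1+\log_2(BG^2)$. Negative exponents are treated in the same
way, using radii below $r$. Now apply Theorem~\ref{thm_tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_analytic}]
Cut $I$ into a bounded number of intervals, and treat each separately. We
choose them so short that, after rescaling the interval to $(-1,1)$, all
functions of $\mathcal V$ are holomorphic on $|z|\le20$. By equivalence of
norms there is a constant $B$ such that
\[
\max_{|z|\le14}|h|\le B\max_{|z|\le1}|h|\qquad\text{for all }
h\in\mathcal V .
\]
Jensen's formula gives (T2).

Take $\Sigma_f=\{-1,1\}$, $L=1$, and $K_0=2$. An annulus as in (T1) has
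$b\le8/3$ and center $|c|<2$, so the Taylor series at $c$ gives (T1). For
(T3), let $\gamma\ge0$ be dominant for $h=f-g$ at a radius $r\le4/3$, and
define $u$ as in the previous proof. Then
\[
2^\gamma u(6)\le u(12)\le\max_{|z|\le14}|h|
\le B\max_{|t|\le3}|h|\le2Bu(6).
\]
So $\gamma$ is bounded, and Theorem~\ref{thm_tame} applies.
\end{proof}

\section{Constructing smooth sets}\label{app_smooth}

\begin{proof}[Proof of Lemma~\ref{lemma_smooth}]
Put $G=100M$ and $\lambda=1+1/G$. For $p\in P$ and $k\in\Z$, call $(p,k)$
\emph{crowded} if some $q\in P$ has $\lambda^k/G\le|q-p|\le G\lambda^k$.
Let $\widehat P$ consist of $P$, the midpoints of its bounded intervals,
and every point $p\pm\lambda^k$ such that $(p,k)$ is crowded and $p$ is a
nearest point of $P$ to it.

\emph{Size.} Choose nested sets $\dots\supset T_k\supset T_{k+1}\supset
\cdots$, where $T_k$ is a maximal $\lambda^k$-separated subset of $P$. Each
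point of $P$, except one that lies in all $T_k$, has a \emph{rank}, namely
the largest $k$ for which it lies in $T_k$.

Let $(p,k)$ be crowded because of $q$. Take $i=k-O(1)$ with
$\lambda^i\le\lambda^k/(4G)$. The points of $T_i$ nearest to $p$ and to $q$
are distinct, and at distance at most $2G\lambda^k$ from each other. So one
of them has rank $k\pm O(1)$, and it lies within $2G\lambda^k$ of $p$.
Charge $(p,k)$ to this point. For fixed $k$, the points $p$ that contribute
$p+\lambda^k$ to $\widehat P$ are $\lambda^k$-separated, and so are those
that contribute $p-\lambda^k$. Hence each point is charged $O(1)$ times,
and $|\widehat P|=O(|P|)$.

\emph{Smoothness.} Let $I$ be an interval of $\widehat P$. By symmetry, we
may assume that $I=(p+a,p+b)$, where $p$ is the nearest point of $P$ to all
of $I$ and $0\le a<b\le\infty$. It suffices to find cells $\Omega$ for
which $\Omega^{3M}$ contains $O(1)$ points of $\widehat P$, since
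$\Omega^{3M}\cap\R$ consists of two intervals.

Suppose first that $I$ contains no point $p+\lambda^k$. Then
$|I|\le a/G$. Take the cell with trace $\overline I$ and radii $|I|$ and
$2|I|$. The real points of $\Omega^{3M}$ are within $7M|I|\le0.07a$ of $I$.
This range meets only the interval of $P$ that contains $I$, and its
distance from $P$ is comparable to $a$ throughout. So it contains $O(1)$
points of $\widehat P$.

Suppose now that $I$ contains points $p+\lambda^k$. None of the
corresponding pairs is crowded, so no $q\in P$ has
$2a/G<|q-p|<Gb/2$. Take the cell with center $p$ whose trace is any given
compact subinterval of $I$. The points of $\Omega^{3M}$ are at distance
between $a/(3M)$ and $3Mb$ from $p$.

To the right of $p$, the points of $\widehat P$ in this range have the form
$p+\lambda^k$, with $\lambda^k\in[a/(3M),a]\cup[b,3Mb]$. There are $O(1)$
of them. To the left, let $p_0$ be the leftmost point of $P$ within
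distance $2a/G$ of $p$. The points of $\widehat P$ in the range have the
form $p_0-\lambda^k$, where $a/(4M)\le\lambda^k\le3Mb$ and $(p_0,k)$ is
crowded. Every $q\in P$ satisfies $|q-p_0|\le4a/G$ or $|q-p_0|\ge Gb/4$.
So $\lambda^k\le4a$ or $\lambda^k\ge b/4$, which again leaves $O(1)$ values
of $k$.
\end{proof}

\end{document}
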